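\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\hM}{\widehat M}
\newcommand{\hn}{\widehat\nabla}

\begin{document}

\title[Projective connections and the Euler characteristic]{Holomorphic projective connections and the Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a holomorphic projective connection on a compact complex manifold with nonzero Euler characteristic is flat. The manifold is not assumed to be K\"ahler, and the same result holds for holomorphic conformal structures. We also disprove the holomorphic projective Lichnerowicz conjecture of Biswas and Dumitrescu in every dimension $n\geq 3$. The counterexamples carry holomorphic projective connections, but no flat one, and no holomorphic affine connection.
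\end{abstract}

\maketitle

\section{Introduction}

A holomorphic projective connection is the infinitesimal version of an atlas with values in $\CP^n$ and projective changes of charts. It is called flat when it comes from such an atlas. Locally, flat connections are exceptional as soon as $n\geq 2$. On a compact complex manifold, however, flatness is often forced by global properties.

Kobayashi and Ochiai showed that a compact K\"ahler--Einstein manifold with a holomorphic projective connection is $\CP^n$, a finite quotient of a torus, or a ball quotient \cite{KO1}. Projective manifolds were then studied by Ye \cite{Ye}, by Jahnke and Radloff \cite{JR1,JR2} and, for more general geometries, by Hwang and Mok \cite{HM} and by Biswas and McKay \cite{BM,Mc}. Much less is known without a K\"ahler metric. On compact complex surfaces all holomorphic projective connections are flat \cite{Du2}. In every dimension the Chern classes satisfy the identities of Gunning, Kobayashi--Ochiai and Kato \cite{Gu,KO1,Kat}. In particular the topological Euler characteristic is
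\begin{equation}\label{euler}
\chi(M)\,=\,(n+1)^{1-n}\,c_1(M)^n .
\end{equation}

Biswas and Dumitrescu proved that non-flat holomorphic projective connections on projective threefolds occur only on finite quotients of abelian threefolds \cite{BD}. There they come from global affine connections. This led them to the following analogue of the projective Lichnerowicz conjecture.

\begin{conjecture}[{\cite[Conjecture 4]{BD}}]\label{conj}
A holomorphic projective connection on a compact complex manifold is flat, unless it is represented by a global holomorphic torsionfree affine connection.
\end{conjecture}

The obstruction to a global representative is the class $c_1(M)\in {\rm H}^1(M,\Omega^1_M)$. So the conjecture says that $c_1\neq0$ forces flatness. Our main result is that $c_1^n\neq 0$ does, on arbitrary compact complex manifolds (see Section \ref{secflat}).

\begin{theorem}\label{main}
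Let $M$ be a compact complex manifold of dimension $n\geq2$ with $\chi(M)\neq 0$, and let $\phi$ be a holomorphic projective connection on $M$. Then:
\begin{enumerate}
\item[(i)] $\phi$ is flat;
\item[(ii)] $\phi$ is the only holomorphic projective connection on $M$;
\item[(iii)] if ${\rm H}^0(M,(T^*M)^{\otimes p})\neq0$ for some $p\geq1$, then $M$ is a quotient of the ball.
\end{enumerate}
\end{theorem}

By \eqref{euler}, Theorem \ref{main} proves Conjecture \ref{conj} whenever $c_1(M)^n\neq0$. For projective manifolds it follows from the works quoted above. But many non-K\"ahler manifolds satisfy its hypotheses. Examples are the twistor spaces of compact oriented hyperbolic four-manifolds \cite{AHS} and Nori's Schottky manifolds with at least two handles \cite{No}.

Conjecture \ref{conj} itself is false in every dimension in which it was open (see Section \ref{secex}).

\begin{theorem}\label{counter}
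For every $n\geq3$ there is a compact complex manifold of dimension $n$ which admits a holomorphic projective connection, but which admits neither a holomorphic affine connection nor a flat holomorphic projective connection.
\end{theorem}

For $n=3$ the manifold is a principal elliptic bundle over a product of two curves of genus two. A second construction shows that the exponent $n$ in the condition $c_1^n\neq0$ cannot be lowered below $n/2$.

\begin{theorem}\label{hopf}
Let $n\geq3$ and $m=\lfloor (n-1)/2\rfloor$. There is a compact complex $n$-manifold $M$, with $c_1(M)^m\neq0$ in ${\rm H}^{2m}(M,\mathbb R)$, which admits a non-flat holomorphic projective connection and no holomorphic affine connection.
\end{theorem}

We do not know what happens for the exponents between $n/2$ and $n-1$.

The proof of Theorem \ref{main} also applies to conformal geometry. The next statement was known for K\"ahler--Einstein manifolds \cite{KO2} and for uniruled projective manifolds \cite{HM}.

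\begin{theorem}\label{conformal}
A holomorphic conformal structure on a compact complex manifold of dimension $n\geq3$ with nonzero Euler characteristic is flat.
\end{theorem}

Here is the idea behind Theorem \ref{main}. The curvature of $\phi$ is a tensor on the Thomas cone of $M$, and its covariant derivatives along the Euler field grow factorially. From the derivatives of high order we build Hermitian metrics on the tangent bundle of the cone, by minimizing a convex function at each point. This gives a volume form on $M$ whose curvature controls a representative of $c_1(M)^n$. In the limit the volume form is invariant under local Killing fields. So one such field makes its curvature degenerate and forces $c_1(M)^n=0$. If there is no local Killing field, a theorem of Dumitrescu shows that $M$ is Moishezon, and the algebraic theory applies. The convexity we use is that of Kempf and Ness \cite{KN}, and the positivity of the minimum is a quantitative form of Kiselman's minimum principle \cite{Ki}.

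Section \ref{seccone} recalls the Thomas cone and the known results we need. The metrics are constructed in Section \ref{secmetric}, and Theorem \ref{main} is proved in Section \ref{secflat}. Section \ref{secex} contains the examples, and Section \ref{secconf} treats conformal structures. All manifolds are assumed connected.

\section{Projective connections and the Thomas cone}\label{seccone}

\subsection{Definitions}

Two holomorphic torsionfree affine connections are \emph{projectively equivalent} if they have the same unparametrized geodesics. Equivalently, their difference has the form
$$
\mathcal J(\upsilon)(X,Y)\,=\,\upsilon(X)Y+\upsilon(Y)X
$$
for a holomorphic one-form $\upsilon$. A \emph{holomorphic projective connection} is a family of such connections on the members of an open cover, projectively equivalent on the overlaps. We identify two families whose union has the same property. These are the normal projective connections of \cite{KO1,JR1}. The connection is \emph{flat} if the local representatives can be chosen flat. It then comes from a \emph{projective structure}, that is, an atlas modeled on $\CP^n$.

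\subsection{The Thomas cone}

Let $\phi$ be a holomorphic projective connection on a manifold $M$ of dimension $n\geq2$. Let $\hM$ be the complement of the zero section in $K_M$, and let $E$ be $n+1$ times the generator of the $\C^*$--action on $\hM$. The Atiyah bundle $\A=T\hM/\C^*$ fits in the exact sequence
$$
0\longrightarrow\mathcal O_M\stackrel{E}{\longrightarrow}\A\longrightarrow TM\longrightarrow0 .
$$
Local coordinates trivialize $K_M$ by $dz_1\wedge\cdots\wedge dz_n$, and so give a frame $(E,\partial_1,\ldots,\partial_n)$ of $\A$. Let $\nabla$ be the local representative of $\phi$ for which this volume form is parallel. The formulas
$$
\hn_{\partial_k}\partial_l=\nabla_{\partial_k}\partial_l-\frac1{n-1}\,{\rm Ricci}(\partial_k,\partial_l)\,E,\qquad \hn E={\rm Id}
$$
define a torsionfree $\C^*$--invariant holomorphic affine connection $\hn$ on $\hM$, the \emph{Thomas connection}. It is independent of the coordinates, it determines $\phi$, and it is flat if and only if $\phi$ is flat. See \cite{Th,BEG} and \cite[Section 7]{Fo}; the computations are the same over $\mathbb R$ and over $\C$.

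For an invariant vector field $Y$ we have $\hn_EY=\hn_YE=Y$. Hence the local holomorphic connections induced by $\hn$ on $\A$ differ by scalar one-forms, and the Atiyah class of $\A$ is scalar. Thus $c(TM)=(1+c_1/(n+1))^{n+1}$ in $\bigoplus_k{\rm H}^k(M,\Omega^k_M)$. For compact $M$ this gives \eqref{euler}.

A \emph{cone tensor of weight $k$} is a holomorphic section of $(\A^*)^{\otimes p}\otimes\A^{\otimes q}$ with $p-q=k$. It is the same as a $\C^*$--invariant holomorphic tensor on $\hM$. If $u$ has weight $k$, then $\hn u$ has weight $k+1$, and
\begin{equation}\label{weight}
\hn_Eu=-ku .
\end{equation}

\begin{lemma}\label{jets}
Let $M$ be compact, let $H_0$ be a Hermitian metric on $\A$, and let $t\neq0$ be a cone tensor of positive weight. For large $N$, the section $s=(t,\hn t,\ldots,\hn^Nt)$ of the corresponding direct sum $\W$ of tensor bundles vanishes nowhere. Put
$$
\Phi_j=\frac1{j!}\,\hn^js\ \in\ {\rm H}^0(M,(\A^*)^{\otimes j}\otimes\W).
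$$
There are a Hermitian metric on $\W$ and a constant $C$ such that, for all $j\geq1$ and everywhere on $M$,
\begin{equation}\label{bounds}
|\Phi_j|_{H_0}\leq C^j,\qquad |\Phi_j(E,\ldots,E)|\geq1 .
\end{equation}
\end{lemma}

\begin{proof}
If all the $\hn^it$ vanished at one point, then $t$ would vanish there to infinite order. So the first assertion follows from compactness. Give $\W$ the orthogonal sum of the metrics induced by $H_0$, multiplied by a constant so that $|s|\geq1$. For a component $u$ of $s$, of weight $k\geq1$, formula \eqref{weight} gives
$$
(\hn^ju)(E,\ldots,E)=(-1)^jk(k+1)\cdots(k+j-1)\,u .
$$
The factor has modulus at least $j!$, which proves the second inequality.

For the first one, cover $M$ by finitely many unit polydiscs whose doubles are relatively compact in coordinate charts. Shrink the radius from $2$ to $1$ in $j$ equal steps, applying $\hn$ once at each step. Each new component is a first derivative of an old one, plus $O(j)$ old components with bounded coefficients. By Cauchy's estimate, the maximum of the components is multiplied by at most $Cj$ at each step. There are $O((n+1)^j)$ components at the end, and $j^j\leq e^jj!$.
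\end{proof}

\subsection{Killing fields and Moishezon manifolds}

Projective connections, and conformal structures in dimension at least three, are rigid geometric structures in the sense of Gromov \cite{Gr}. They remain rigid when another geometric structure, such as a cone tensor, is added to them. Let $a(M)$ denote the algebraic dimension of $M$.

\begin{theorem}[{\cite[Theorem 3]{Du1}, \cite[Theorem 2.1]{Du3}}]\label{killing}
Let $M$ be a compact complex $n$-manifold with a holomorphic rigid geometric structure. Outside a nowhere dense analytic subset, the orbits of the local Killing Lie algebra have dimension at least $n-a(M)$.
\end{theorem}

The Moishezon case $a(M)=n$ is covered by known results.

\begin{lemma}\label{algebraic}
Let $M$ be a Moishezon manifold with $c_1(M)^n\neq0$. Suppose that it carries a holomorphic projective connection, or a holomorphic conformal structure with $n\geq3$. Then either $K_M$ is ample, or $M$ is $\CP^n$ (respectively the quadric) with its standard flat structure.
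\end{lemma}

\begin{proof}
A Moishezon manifold with a holomorphic Cartan geometry is projective \cite[Corollary 2]{BM}. If it contains a rational curve and the model is $G/P$ with $P$ a maximal parabolic subgroup, then it is the model \cite[Theorem 2]{BM}; see also \cite{JR1} for projective connections. Otherwise $K_M$ is nef by Mori's cone theorem, and it is big because $K_M^n\neq0$. A projective manifold of general type without rational curves has ample canonical bundle \cite{Kaw}.
\end{proof}

\section{Hermitian metrics attached to a cone tensor}\label{secmetric}

We keep the setting of Lemma \ref{jets}. The metrics $H_0$ on $\A$ and the one on $\W$ are fixed, and so is a Hermitian form $\omega$ on $M$. We write $dd^c=\sqrt{-1}\,\partial\overline\partial$ and identify real $(1,1)$--forms with Hermitian forms. For any $(1,1)$--form $\gamma$ we put $\det\gamma=\gamma^n/\omega^n$. Functions on $M$ are integrated against $\omega^n$.

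The construction depends on an integer $j\geq1$ and on $\varepsilon\in(0,1]$. \emph{From now on, $C$ denotes positive constants independent of $j$ and $\varepsilon$.}

For $x\in M$ and a Hermitian inner product $H$ on $\A_x$, put
$$
\alpha(H)=|\Phi_j(x)|_H^{2/j},\qquad \beta(H)=\varepsilon\,{\rm tr}_HH_0 .
$$
Explicitly, if $(e_i)$ is an $H$--orthonormal basis, then
\begin{equation}\label{ab}
\alpha(H)^j=\sum_{i_1,\ldots,i_j}|\Phi_j(e_{i_1},\ldots,e_{i_j})|^2,\qquad \beta(H)=\varepsilon\sum_i|e_i|^2_{H_0}.
\end{equation}
Define
$$
F(H)=\alpha(H)+\beta(H)+\log|E|_H^2+\log\frac{\det H}{\det H_0}.
$$

\begin{lemma}\label{minimum}
At each point, $F$ has a unique minimizer $H$, and it depends smoothly on $(x,\varepsilon)$. Write $f=f_{j,\varepsilon}$, $\alpha$ and $\beta$ for the values at this minimizer. Then
\begin{equation}\label{basic}
f\leq C,\qquad \alpha+\beta=n+2,\qquad |E|_H^2\geq\frac1{n+2},\qquad \varepsilon\frac{\partial f}{\partial\varepsilon}=\beta .
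\end{equation}
\end{lemma}

\begin{proof}
A geodesic in the symmetric space of Hermitian inner products has the form $\tau\mapsto{\rm diag}(e^{\lambda_i\tau})$ in a suitable basis. Along it $\log\det H$ is affine. The functions $\alpha^j$, $\beta$ and $|E|^2$ are positive combinations of exponentials in $\tau$, so their logarithms are convex. Moreover $\beta''>0$ unless all $\lambda_i$ vanish. Therefore $F$ has positive definite Hessian.

If $\mu_0\leq\cdots\leq\mu_n$ are the eigenvalues of $H$ with respect to $H_0$, then
$$
F(H)\geq\sum_i\Big(\frac{\varepsilon}{\mu_i}+\log\mu_i\Big)+\log\mu_0-C .
$$
So $F$ is proper and bounded below. It thus has a unique critical point, which is a nondegenerate minimum. Smoothness follows from the implicit function theorem.

We have $f\leq F(H_0)\leq C$ by \eqref{bounds}. Replacing $H$ by $cH$ divides $\alpha+\beta$ by $c$ and adds $(n+2)\log c$ to the remaining terms. Hence $\alpha+\beta=n+2$ at the minimum. By \eqref{bounds} again, $1\leq|\Phi_j|_H|E|_H^j$, so $\alpha|E|_H^2\geq1$. The last formula holds because $H$ is a critical point.
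\end{proof}

From now on $H$ is the smooth metric on $\A$ given by Lemma \ref{minimum}, and $D$ is its Chern connection. Define a semipositive Hermitian form on $TM$ by
$$
\Sigma(\xi,\overline\xi)=\frac{|(D_\xi E)^\perp|_H^2}{|E|_H^2},
$$
where $\perp$ denotes the component $H$--orthogonal to $E$. Let $\rho=dd^c\log\det H_0$, computed in any holomorphic frame. This is a fixed smooth form on $M$.

\begin{lemma}\label{hessian}
We have
\begin{equation}\label{key}
\Sigma\ \leq\ dd^cf+\rho+C\Big(\beta+\frac1j\Big)\omega .
\end{equation}
In particular $0\leq\Sigma\leq dd^cf+C\omega$.
\end{lemma}

\begin{proof}
Take coordinates $z$ centered at $x$, and a holomorphic frame $(e_i)$ of $\A$ in which the matrix of $H$ is ${\rm Id}+O(|z|^2)$. Let $H'$ be the local metric for which this frame is orthonormal. Since $H$ is a critical point of $F$ in every fiber, $F(H')-f=O(|z|^4)$. So $dd^cf=dd^cF(H')$ at $x$, and we estimate the four terms of $F(H')$.

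If $\sigma_1,\ldots,\sigma_r$ are holomorphic sections of a Hermitian bundle without common zero, then $dd^c\log\sum|\sigma_\nu|^2\geq-C\omega$. Here $C$ depends only on a bound for the curvature of the bundle, and not on $r$. We apply this to the two sums in \eqref{ab}, which involve the fixed Hermitian bundles $\W$ and $(\A,H_0)$. At $x$ we obtain
$$
dd^c\alpha(H')\geq\alpha\,dd^c\log\alpha(H')\geq-\frac{C\alpha}{j}\,\omega,\qquad dd^c\beta(H')\geq-C\beta\,\omega .
$$
Next, $dd^c\log|E|^2_{H'}=\Sigma$ at $x$, because there $D$ is ordinary differentiation in the frame $(e_i)$. Finally $dd^c\log(\det H'/\det H_0)=-\rho$. Both assertions follow, since $\alpha,\beta\leq n+2$.
\end{proof}

The smooth section $\theta=\langle\,\cdot\,,E\rangle_H/|E|^2_H$ of $\A^*$ satisfies $\theta(E)=1$. So $\eta=\overline\partial\theta$ annihilates $E$, and is a complex $(1,1)$--form on $M$.

\begin{lemma}\label{chern}
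There is a constant $\gamma_n\neq0$, depending only on $n$, such that $\int_M\det\eta=\gamma_n\,c_1(M)^n$. Moreover
\begin{equation}\label{det}
|\det\eta|^2\leq C\,e^f\det\Sigma .
\end{equation}
\end{lemma}

\begin{proof}
The form $(n+1)\theta$ is a connection form of type $(1,0)$ on $\hM\to M$, and $(n+1)\eta$ is the $(1,1)$--part of its curvature. So $(n+1)\eta$ differs from the curvature of a Hermitian metric on $K_M$ by the $\overline\partial$ of a $(1,0)$--form. Stokes' formula gives the first assertion.

Differentiating $\theta$ in the frame used in Lemma \ref{hessian}, we find
$$
\overline\partial_{\overline\xi}\,\theta=\frac{\langle\,\cdot\,,(D_\xi E)^\perp\rangle_H}{|E|_H^2}.
$$
Let $h$ be the quotient metric on $TM$. Taking norms gives
\begin{equation}\label{norm}
|E|_H^2\,|\eta(\,\cdot\,,\overline\xi)|^2_h=\Sigma(\xi,\overline\xi).
\end{equation}
In a coordinate frame $(E,\partial_1,\ldots,\partial_n)$ we have $\det H=|E|_H^2\det h$. So the determinant of \eqref{norm} reads
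$$
|\det(\eta_{k\overline l})|^2=|E|_H^{-2n-4}\,\big(|E|_H^2\det H\big)\,\det(\Sigma_{k\overline l}).
$$
By \eqref{basic} the first factor is bounded, and the second equals $e^{f-n-2}\det H_0$.
\end{proof}

\section{Flatness when the Euler characteristic is nonzero}\label{secflat}

\begin{proposition}\label{moishezon}
Let $M$ be a compact complex manifold of dimension $n\geq2$ with a holomorphic projective connection $\phi$ and a cone tensor $t\neq0$ of positive weight. If $c_1(M)^n\neq0$, then $M$ is Moishezon.
\end{proposition}

\begin{proof}
Suppose that $c_1(M)^n\neq0$ and $a(M)<n$.

\emph{Step 1: an $L^2$ bound.} Put $g=e^{f/n}$ and $m=\sup_Mg$. Since $g\,dd^cf\leq n\,dd^cg$, Lemma \ref{hessian} gives
$$
0\leq g\Sigma\leq n\,dd^cg+Cm\,\omega .
$$
On each ball of a fixed finite atlas we therefore have $g\Sigma\leq dd^cv$, where $v=ng+Cm|z|^2$ is plurisubharmonic and $|v|\leq Cm$. By the Chern--Levine--Nirenberg inequality \cite[III.3]{De}, the mass of $(dd^cv)^n$ on a smaller ball is at most $C\sup|v|^n$. We may assume that the smaller balls cover $M$. With \eqref{det} and \eqref{basic} we get
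\begin{equation}\label{L2}
\int_M|\det\eta|^2\leq C\int_M\det(g\Sigma)\leq C\sup_Me^f\leq C .
\end{equation}

\emph{Step 2: choice of a sequence.} By Lemma \ref{chern}, $\int_M\det\eta$ is a fixed nonzero number. So \eqref{L2} shows that $\sup_Mf\geq-C$. We also have $f\leq C$ and $dd^cf\geq-C\omega$. By the compactness theorem for quasi-plurisubharmonic functions, the family $(f_{j,\varepsilon})$ is relatively compact in $L^1(M)$.

Fix $j$. As $\varepsilon$ decreases to $0$, the functions $f_{j,\varepsilon}$ decrease to
$$
f_{j,0}=\inf_H\Big(\alpha(H)+\log|E|_H^2+\log\frac{\det H}{\det H_0}\Big),
$$
and the convergence holds in $L^1(M)$. By \eqref{basic},
$$
\int_0^1\Big(\int_M\beta\Big)\frac{d\varepsilon}{\varepsilon}=\int_M(f_{j,1}-f_{j,0})<\infty .
$$
Hence we can choose $\varepsilon=\varepsilon_j$ such that $\int_M\beta\leq1/j$ and $\|f_{j,\varepsilon_j}-f_{j,0}\|_{L^1}\leq1/j$. Denote the corresponding forms by $\Sigma_j$ and $\eta_j$. After passing to a subsequence, $f_{j,\varepsilon_j}$ and $f_{j,0}$ converge in $L^1(M)$ to the same function $f_\infty$.

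\emph{Step 3: invariance of the limit.} Apply Theorem \ref{killing} to the rigid structure $(\phi,t)$. Almost every point of $M$ is then the center of a coordinate polydisc $U$, relatively compact in its chart, on which $\partial/\partial z_1$ preserves $\phi$ and $t$. Take a holomorphic frame of $\A$ invariant under this field. In that frame, and in the induced frame of $\W$, the components of $E$ and of all the $\Phi_j$ are independent of $z_1$. Computing determinants in this frame, put
$$
u_j=f_{j,0}+\log\det H_0=\inf_H\big(\alpha(H)+\log|E|_H^2+\log\det H\big).
$$

Define $u_j'$ by the same infimum, but using on $\W|_U$ the metric for which the frame is orthonormal. Then $u'_j$ is independent of $z_1$. This change of metric multiplies $\alpha(H)$ by a factor between $C^{-1/j}$ and $C^{1/j}$. By rescaling $H$, one sees that multiplying $\alpha$ by a constant $c$ changes the infimum by $(n+2)\log c$. Consequently
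$$
u_j-C/j\leq u_j'\leq u_j+C/j .
$$
It follows that $u_\infty=f_\infty+\log\det H_0$ is independent of $z_1$, as a distribution on $U$.

\emph{Step 4: conclusion.} Let $\psi\geq0$ be a test function on $U$. We integrate the diagonal entries of \eqref{key} against $\psi$, using Lebesgue measure. The error term tends to zero by Step 2, so
$$
\limsup_j\int\psi\,(\Sigma_j)_{k\overline k}\ \leq\ \int u_\infty\,\frac{\partial^2\psi}{\partial z_k\partial\overline z_k}.
$$
The right side is finite for every $k$, and by Step 3 it is zero for $k=1$. The inequalities of Hadamard and H\"older give
$$
\int\psi\,(\det\Sigma_j)^{1/n}\leq C\prod_{k=1}^n\Big(\int\psi\,(\Sigma_j)_{k\overline k}\Big)^{1/n}\longrightarrow0 .
$$
The polydiscs $U$ cover a set of full measure, so $\det\Sigma_j\to0$ in measure on $M$. By \eqref{det} and the bound $f\leq C$, also $\det\eta_j\to0$ in measure. This sequence is bounded in $L^2$ by \eqref{L2}, so it tends to zero in $L^1$. Lemma \ref{chern} now gives $c_1(M)^n=0$, a contradiction.
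\end{proof}

\subsection{Proof of Theorem \ref{main}}

By \eqref{euler} we have $c_1(M)^n\neq0$.

Suppose first that every cone tensor of positive weight vanishes. The curvature of $\hn$ has weight two, so $\phi$ is flat. The difference of the Thomas connections of two projective connections has weight one, so $\phi$ is unique. Since $T^*M\subset\A^*$, the hypothesis of (iii) does not occur.

Suppose now that there is a nonzero cone tensor of positive weight. Then $M$ is Moishezon by Proposition \ref{moishezon}. It is not $\CP^n$, where $\A\simeq\mathcal O(1)^{\oplus(n+1)}$ and no such tensor exists. By Lemma \ref{algebraic}, $K_M$ is ample. Hence $M$ is K\"ahler--Einstein by the theorem of Aubin and Yau, and it is a ball quotient by \cite{KO1}. On a compact ball quotient of dimension at least two, the standard flat connection is the only holomorphic projective connection (\cite[Theorem 1]{BD}, based on \cite{MY}). So the three statements hold in this case too. \qed

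\section{Non-flat connections without affine representative}\label{secex}

\subsection{Torus bundles over products}

A product of flat Thomas cones is again a flat cone (compare \cite{Ar}). We write its geodesic equations in a form which still makes sense after a twist by holomorphic two-forms. The twist is the one by which the Iwasawa manifold is obtained from a torus.

Let $k\geq1$. For $0\leq i\leq k$, let $S_i$ be a compact K\"ahler manifold of dimension $m_i\geq1$, with a projective structure and with $c_1(S_i)\neq0$ in real cohomology. Put $S=S_0\times\cdots\times S_k$. The classes
$$
\ell_i=\frac{c_1(K_{S_i})}{m_i+1}\in{\rm H}^{1,1}(S)
$$
are linearly independent. Let $\Lambda=\mathbb Z[e^{2\pi\sqrt{-1}/3}]$ and $\mathbb T=\C/\Lambda$. Suppose we are given classes in ${\rm H}^2(S,\Lambda)$ whose images in ${\rm H}^2(S,\C)$ are
\begin{equation}\label{classes}
e_i=N(\ell_i-\ell_0)+\sigma_i,\qquad \sigma_i\in{\rm H}^{2,0}(S),\qquad 1\leq i\leq k,
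\end{equation}
where $N=\prod(m_i+1)$. They vanish in ${\rm H}^2(S,\mathcal O_S)$. By the exact sequence of $\Lambda\subset\mathcal O_S$, they are the Chern classes of holomorphic principal $\mathbb T$--bundles. The Atiyah class of such a bundle is, up to a nonzero constant, the $(1,1)$--part of its Chern class (see \cite{Ho}). Let
$$
\pi:M\longrightarrow S
$$
be the fiber product of these bundles. It is a principal $\mathbb T^k$--bundle, of dimension $n=k+\sum m_i$, and $K_M=\pi^*K_S$.

\begin{proposition}\label{existence}
The manifold $M$ admits a holomorphic projective connection, while $K_M$ admits no holomorphic connection.
\end{proposition}

\begin{proof}
Cover $S$ by small open sets $U_a$. On the projection of $U_a$ to $S_i$ choose a projective chart with values in $\C^{m_i}$, and let $\nabla^i_a$ be the flat affine connection of this chart. A change of charts is a fractional linear map. If $\lambda$ is its denominator, its Jacobian is a constant times $\lambda^{-m_i-1}$. With $\upsilon^i_{ab}=-d\log\lambda$ we have
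\begin{equation}\label{ups}
\nabla_a^i-\nabla_b^i=\mathcal J(\upsilon^i_{ab}),\qquad \nabla^i_b\upsilon^i_{ab}=\upsilon^i_{ab}\otimes\upsilon^i_{ab}.
\end{equation}
The cocycle $(\upsilon^i_{ab})$ represents $\ell_i$ in ${\rm H}^1(S,\Omega^1_S)$, up to a nonzero constant independent of $i$.

By \eqref{classes}, the cocycle $\upsilon^0_{ab}-\upsilon^i_{ab}$ therefore represents a nonzero multiple of the Atiyah class of the $i$-th elliptic bundle. After refining the cover, we find one-forms $\vartheta^i_a$ on $\pi^{-1}(U_a)$, equal to a fixed nonzero constant times holomorphic connection forms of that bundle, such that
\begin{equation}\label{theta}
\vartheta^i_a-\vartheta^i_b=\upsilon^0_{ab}-\upsilon^i_{ab}.
\end{equation}
Put $\vartheta^0_a=0$, so that \eqref{theta} holds for $i=0$ too.

For a curve $\gamma$ in $\pi^{-1}(U_a)$, let $x_i$ be its projection to $S_i$, and put $p_i=\vartheta^i_a(\dot\gamma)$. Then $(\dot x_0,\ldots,\dot x_k,p_1,\ldots,p_k)$ are the components of $\dot\gamma$ in a splitting of $TM$. There is a unique holomorphic torsionfree affine connection $\nabla_a$ on $\pi^{-1}(U_a)$ for which the acceleration of every curve has the components
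\begin{equation}\label{acc}
(\nabla^i_a)_{\dot x_i}\dot x_i+2p_i\dot x_i\quad(0\leq i\leq k),\qquad \dot p_i+p_i^2\quad(1\leq i\leq k).
\end{equation}

We check that $\nabla_a$ and $\nabla_b$ are projectively equivalent. Let $\gamma$ be a geodesic of $\nabla_b$. For $0\leq i\leq k$ put
$$
r_i=\vartheta_b^i(\dot\gamma),\qquad y_i=\upsilon^i_{ab}(\dot x_i),\qquad q_i=r_i-y_i .
$$
The geodesic equations and \eqref{ups} give $\dot r_i=-r_i^2$ and $\dot y_i=y_i^2-2r_iy_i$. Hence
$$
\dot q_i=-q_i^2,\qquad (\nabla_a^i)_{\dot x_i}\dot x_i=-2q_i\dot x_i .
$$
By \eqref{theta} we have $p_i=q_i-q_0$. So the components \eqref{acc} are $-2q_0\dot x_i$ and
$$
-q_i^2+q_0^2+(q_i-q_0)^2=-2q_0p_i .
$$
Thus the $\nabla_a$--acceleration of $\gamma$ is $-2q_0\dot\gamma$, and $\gamma$ is a reparametrized geodesic of $\nabla_a$. The $\nabla_a$ therefore define a holomorphic projective connection.

Now suppose that $\pi^*K_S$ has a holomorphic connection, and use local frames coming from $K_S$. The fibers of $\pi$ are compact, so the connection forms are $\kappa_a+\sum_{i\geq1}c_{a,i}\vartheta^i_a$, with $\kappa_a$ and $c_{a,i}$ pulled back from $U_a$. Their differences come from $S$. So the $c_{a,i}$ glue to holomorphic functions on $S$, and are constant. By \eqref{theta}, the class $c_1(K_S)=\sum(m_i+1)\ell_i$ is then a linear combination of the $\ell_i-\ell_0$. This is impossible, since its coefficients do not add up to zero.
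\end{proof}

\begin{proposition}\label{noflat}
Assume that $\sigma_1\neq0$ and that $\sigma_i=0$ for $i>1$. Then $M$ admits no flat holomorphic projective connection.
\end{proposition}

\begin{proof}
Suppose that $\hn$ is the Thomas connection of a flat one. The map $g\mapsto g^*\hn-\hn$ is holomorphic from $\mathbb T^k$ to a finite dimensional space of cone tensors, so it vanishes. Thus $\hn$ is invariant under the group $G=\C^*\times\mathbb T^k$.

The map $\hM\to S$ is a principal $G$--bundle. The quotient $\B=T\hM/G$ is a holomorphic bundle of rank $n+1$ on $S$, and it is an extension of $TS$ by a trivial bundle. Let $X_1,\ldots,X_k$ be the generators of the action of $\mathbb T^k$ on $\hM$, and put $A_i=\hn X_i$. The $X_i$ are commuting affine Killing fields of a flat torsionfree connection. Hence the endomorphisms $A_i$ are parallel and $G$--invariant, and they commute. Their joint generalized eigenspaces give a holomorphic decomposition $\B=\bigoplus_\lambda\B_\lambda$, indexed by finitely many $\lambda\in\C^k$.

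Choose smooth principal connections on the factors of $\hM\to S$. Let $\varpi_0,\ldots,\varpi_k$ be their connection forms, in the basis $E,X_1,\ldots,X_k$. Then $[d\varpi_i]=\pm e_i$ for $i\geq1$. On $G$--invariant sections we have $\hn_E={\rm Id}$ and $\hn_{X_i}=A_i$. So, viewing $\hn$ as a flat smooth connection,
$$
\hn-\varpi_0\,{\rm Id}-\sum_{i\geq1}\varpi_iA_i
$$
descends to a connection on $\B$. It preserves each $\B_\lambda$, and its curvature is $-d\varpi_0\,{\rm Id}-\sum d\varpi_i\,A_i$. Triangularizing the $A_i$ simultaneously, we get
$$
{\rm ch}(\B_\lambda)={\rm rk}(\B_\lambda)\,e^{x_\lambda},\qquad x_\lambda=\frac1{2\pi\sqrt{-1}}\Big([d\varpi_0]+\sum_{i\geq1}\lambda_i[d\varpi_i]\Big).
$$

Each $x_\lambda$ is of type $(1,1)$, because $\B_\lambda$ is holomorphic. The $(2,0)$--part of $x_\lambda-x_\mu$ is a nonzero constant times $(\lambda_1-\mu_1)\sigma_1$, so $\lambda_1=\mu_1$. Hence $x_\lambda-x_\mu$ is a combination of the $\ell_i-\ell_0$ with $i>1$. It follows that
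$$
{\rm ch}_2({\rm End}\,\B)=\frac12\sum_{\lambda,\mu}{\rm rk}(\B_\lambda)\,{\rm rk}(\B_\mu)\,(x_\lambda-x_\mu)^2
$$
is pulled back from $\prod_{i\neq1}S_i$. On the other hand
$$
{\rm ch}_2({\rm End}\,\B)=2(n+1)\,{\rm ch}_2(TS)-c_1(S)^2 .
$$
The K\"unneth component of this class in ${\rm H}^2(S_0)\otimes{\rm H}^2(S_1)$ is $-2c_1(S_0)c_1(S_1)\neq0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{counter}}

Let $Y$ be a double cover of $\mathbb T$ branched at two points. It is a curve of genus two, and uniformization gives it a projective structure. Let $Z$ be the Cartwright--Steger surface. It is a smooth compact quotient of the two-dimensional ball whose Albanese torus is $\mathbb T$ \cite[Main Theorem]{CKY}. Take
$$
S=Y\times Y\ \ (n=3),\qquad S=Y\times Z\ \ (n=4),\qquad S=Y\times Y\times\CP^{n-4}\ \ (n\geq5).
$$
So $k=1$ in the first two cases and $k=2$ in the last, and always $k+\dim S=n$.

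In each case there are nonconstant holomorphic maps $g_i:S_i\to\mathbb T$ for $i=0,1$. If $w$ is the coordinate of $\C$, the forms $g_i^*dw$ have periods in $\Lambda$. Since $\Lambda$ is a ring, the nonzero class
$$
\sigma_1=[g_0^*dw\wedge g_1^*dw]\in{\rm H}^{2,0}(S)
$$
comes from ${\rm H}^2(S,\Lambda)$. The classes $N\ell_i$ are integral. So \eqref{classes} is realized with this $\sigma_1$, and with $\sigma_2=0$ when $k=2$. A holomorphic affine connection on $M$ would induce a holomorphic connection on $K_M$. The theorem now follows from Propositions \ref{existence} and \ref{noflat}. \qed

\subsection{Proof of Theorem \ref{hopf}}

We use resonant monomials, as for affine connections on Hopf surfaces \cite{IKO}. Put $r=n-m$, so that $r\geq m+1\geq2$. Let $\Gamma\subset{\rm SU}(m,1)$ be a torsionfree cocompact lattice, and let $B$ be the quotient by $\Gamma$ of the ball $\mathbb B\subset\CP^m$. The tautological line bundle descends to a line bundle $L$ on $B$. It is ample, because $L^{m+1}=K_B$. Choose $p\geq1$ large enough that there is a nonzero section
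$$
q\in{\rm H}^0(B,S^2T^*B\otimes L^{p-1}).
$$

The group $\Gamma$ acts, through the variable $u$, on the open set
$$
\{[u:z]\in\mathbb P(\C^{m+1}\oplus\C^r)\ \mid\ u\neq0,\ [u]\in\mathbb B,\ z\neq0\}\subset\CP^n .
$$
The quotient $M'$ is the complement of the zero section in $(L^{-1})^{\oplus r}\to B$. Let $\delta$ multiply $z_2$ by $2^p$ and the other $z_i$ by $2$. Then $M=M'/\langle\delta\rangle$ is a compact bundle of Hopf manifolds over $B$, with a flat projective connection $\phi_0$.

On $M'$, the coordinate $z_1$ is a section of $L^{-1}$, and $\partial/\partial z_2$ is a section of $TM'\otimes L$. So
$$
\Theta=z_1^p\,q\otimes\frac{\partial}{\partial z_2}
$$
is a section of $S^2T^*M'\otimes TM'$, and it is $\delta$--invariant. Adding $\Theta$ to the local representatives of $\phi_0$ gives a holomorphic projective connection $\phi$ on $M$. In an affine chart $u=(1,\tau)$, the representative of $\phi$ obtained from the standard connection has curvature
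$$
R\Big(\frac{\partial}{\partial z_1},\frac{\partial}{\partial\tau_a}\Big)\frac{\partial}{\partial\tau_b}=p\,z_1^{p-1}q_{ab}(\tau)\frac{\partial}{\partial z_2}.
$$
For a projectively flat connection, $R(X,Y)Z$ lies in the span of $X,Y,Z$. Hence $\phi$ is not flat.

The bundle $K_{M'}$ is the pull-back of $L^{n+1}$. Since $m<r$, the Gysin sequence shows that ${\rm H}^{2m}(B,\mathbb R)\to{\rm H}^{2m}(M',\mathbb R)$ is injective. So $c_1(M')^m\neq0$, and therefore $c_1(M)^m\neq0$.

Finally, a holomorphic connection on $K_M$ would lift to $K_{M'}$. As $r\geq2$, it would extend across the zero section by Hartogs' theorem. Restricting to that section would give a holomorphic connection on the ample bundle $L^{n+1}$ over $B$, which is impossible. \qed

\section{Holomorphic conformal structures}\label{secconf}

A holomorphic conformal structure is a nowhere degenerate holomorphic quadratic form on $TM$ with values in a line bundle $\mathcal N$. Assume that $M$ is compact and $n\geq3$. We use the tractor calculus of \cite{BEG}, whose local formulas hold in the holomorphic category.

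In this section $\A$ is the standard tractor bundle twisted by the densities of weight one. It is globally defined and has rank $n+2$. It carries a nondegenerate $\mathcal N$--valued quadratic form $Q$ and a nowhere vanishing isotropic section $E$. The $Q$--orthogonal $\A'$ of $E$ is the Atiyah bundle of $K_M$, and $Q$ induces the conformal structure on $\A'/\mathcal O_ME=TM$.

Cone tensors of weight $k$ are defined as before. They are the tractor fields of conformal weight $-k$. The Thomas operator $\mathbb D$ is a natural second order operator which adds one covariant index. For a local metric in the conformal class, the three components of $\mathbb Du$ are
\begin{equation}\label{D}
(\mathbb Du)(E)=k(2k+2-n)u,\qquad -(2k+2-n)\nabla u,\qquad -(\Delta-kJ)u .
\end{equation}
Here $\nabla$ is the tractor connection coupled to the Levi-Civita connection, $\Delta$ is its Laplacian, and $J$ is the trace of the Schouten tensor.

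\begin{proof}[Proof of Theorem \ref{conformal}]
We have $c(TM)=(1+c_1/n)^{n+2}/(1+2c_1/n)$ in $\bigoplus_k{\rm H}^k(M,\Omega^k_M)$ \cite{KO2}. So $c_1(M)^n\neq0$. Suppose that the tractor curvature $\kappa\in{\rm H}^0(M,\Omega^2_M\otimes{\rm End}\,\A)$ is not zero. Then $Q(E,\cdot)\wedge\kappa$, with one index raised by $Q$, is a nonzero cone tensor of weight one. Let $t$ be its $n$-th tensor power. We show that $M$ is Moishezon, by making the following changes in Sections \ref{seccone}--\ref{secflat}.

\emph{Lemma \ref{jets}.} Take $s=(t,\mathbb Dt,\ldots,\mathbb D^Nt)$ and $\Phi_j=\mathbb D^js/(j!)^2$. All weights which occur satisfy $k\geq n$, so $2k+2-n\geq k$. By the middle term of \eqref{D}, a common zero of all the $\mathbb D^it$ would be a zero of infinite order. So $s$ vanishes nowhere for large $N$. The first term of \eqref{D} gives the lower bound in \eqref{bounds}. The upper bound follows from Cauchy's estimate as before, each step now costing a factor $Cj^2$.

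\emph{Lemma \ref{minimum}.} Call a basis of $\A_x$ conformal if $Q$ has the form $c\sum w_i^2$ in it. Call an inner product admissible if it has an orthonormal conformal basis. The admissible inner products form the symmetric space of ${\rm CO}(n+2,\C)$. This is a closed totally geodesic submanifold of the space of all inner products, and it is stable under scaling. Choose $H_0$ admissible, and minimize $F$ among admissible $H$. The lemma holds with $n+3$ in place of $n+2$.

\emph{Lemma \ref{hessian}.} In a holomorphic conformal frame which is orthonormal at $x$, the matrix of $H$ is ${\rm Id}+\sum(z_kB_k+\overline z_kB_k^*)+O(|z|^2)$, with $B_k\in\mathfrak{co}(n+2,\C)$. The linear term is removed by the change of frame $\exp(-\sum z_kB_k)$. So the frame in the proof can be taken conformal. Then $H'$ is admissible, and the proof applies.

\emph{Lemma \ref{chern}.} Restrict $\theta$ to $\A'$, and let $h$ be the metric induced on the quotient $TM$ of $\A'$. Then \eqref{norm} holds with $\leq$ in place of equality. After a real orthogonal change of an orthonormal conformal basis, $E$ is a multiple of $e_{n+1}+\sqrt{-1}\,e_{n+2}$. The vectors $e_1,\ldots,e_n$ then give an $h$--orthonormal conformal basis of $T_xM$, with the same factor $c$. Therefore
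$$
\frac{\det h}{\det h_0}=\Big(\frac{\det H}{\det H_0}\Big)^{n/(n+2)},
$$
where $h_0$ is induced by $H_0$. Since $|E|_H$ is bounded below, \eqref{det} becomes
$$
|\det\eta|^2\leq Ce^{nf/(n+2)}\det\Sigma .
$$

\emph{Proposition \ref{moishezon}.} Use $g=e^{f/(n+2)}$ in Step 1, and $n+3$ in place of $n+2$ in Step 3. The rest of the proof is unchanged.

Thus $M$ is Moishezon. Since the structure is not flat, Lemma \ref{algebraic} shows that $K_M$ is ample, so $M$ is K\"ahler--Einstein. But holomorphic conformal structures on compact K\"ahler--Einstein manifolds are flat \cite{KO2}. This contradiction completes the proof.
\end{proof}

\end{document}
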